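\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setting}[theorem]{Setting}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Tbb}{\mathbb T}
\newcommand{\glie}{\mathfrak g}
\newcommand{\clie}{\mathfrak c}
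\newcommand{\nlie}{\mathfrak n}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Scal}{\mathcal S}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\title[$C^1$ Anosov actions of lattices]{On the classification of $C^1$ Anosov actions by higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Gamma$ be a lattice in a connected simple Lie group of real rank at least two. Suppose that a $C^1$ action of $\Gamma$ on a closed connected manifold contains an Anosov diffeomorphism and preserves a volume, or any probability measure of full support. We prove that it is topologically conjugate to an affine action on an infranilmanifold. Lee and Maldonado obtained this classification for volume-preserving actions of class $C^{2+\eta}$. The conjugacy belongs to $W^{1,p}$ for every finite $p$, and it need not be $C^1$. If the action is $C^r$, where $r>1$ is not an integer or $r=\infty$, then the conjugacy is a $C^r$ diffeomorphism.
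\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold. Recall that $f\in\Diff^1(M)$ is \textbf{Anosov} when $TM$ is the sum of two continuous invariant subbundles $E^s$ and $E^u$ with
\[
\|Df^n|_{E^s}\|\le C\lambda^n,\qquad \|Df^{-n}|_{E^u}\|\le C\lambda^n\qquad(n\ge0)
\]
for some $\lambda<1$. An action of a group is an \textbf{Anosov action} when one of its elements is Anosov. The definition involves one derivative, so the natural class in which to classify such actions is $C^1$.

The models are affine actions on infranilmanifolds. An \textbf{infranilmanifold} is a closed manifold $\Pi\backslash N$, where $N$ is a simply connected nilpotent Lie group and $\Pi<N\rtimes\operatorname{Aut}(N)$ is discrete, is torsion-free, and has finite image in $\operatorname{Aut}(N)$. Its \textbf{affine} maps are those induced by $N\rtimes\operatorname{Aut}(N)$. Lee and Maldonado \cite{LM} recently proved that a volume-preserving $C^{2+\eta}$ Anosov action of a lattice in a higher-rank simple Lie group is conjugate to such a model. This settled a conjecture recorded in \cite{Fi,BRHW}. We prove the classification in class $C^1$. For the most familiar lattices it reads as follows.

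\begin{coro}[Theorem~\ref{main} for $\SL(n,\Zbb)$]
For $n\ge3$, every volume-preserving $C^1$ Anosov action of $\SL(n,\Zbb)$ on a closed connected manifold is topologically conjugate to an affine action on an infranilmanifold.
\end{coro}

In the general statement the volume is replaced by any measure of full support.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ of real rank at least two, and let $M$ be a closed connected smooth manifold. Let $\alpha\colon\Gamma\to\Diff^1(M)$ be an Anosov action that preserves a Borel probability measure of full support. Then there are an affine action $\alpha_0$ of $\Gamma$ on an infranilmanifold $X$ and a homeomorphism $h\colon M\to X$ with
\[
h\circ\alpha(\gamma)=\alpha_0(\gamma)\circ h\qquad(\gamma\in\Gamma).
\]
Moreover:
\begin{enumerate}
\item $h\in W^{1,p}$ for every $p<\infty$, and both $h$ and $h^{-1}$ are H\"older with every exponent less than $1$.
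\item If $\alpha$ is $C^r$, where $r\in(1,\infty]$ is not an integer, then $h$ is a $C^r$ diffeomorphism.
\end{enumerate}
\end{theorem}

Part (2) contains \cite[Theorem~1.1]{LM} and removes the loss of H\"older exponent in that theorem. We do not use that theorem in the proof. Part (2) fails at $r=1$.

\begin{proposition}\label{sharp}
For $n\ge3$ there is a volume-preserving $C^1$ Anosov action of $\SL(n,\Zbb)$ on $\Tbb^{2n}$ that is not $C^1$ conjugate to an affine action. There is also an action satisfying the hypotheses of Theorem~\ref{main} that is not bi-Lipschitz conjugate to an affine action.
\end{proposition}

The argument of \cite{LM} uses smoothness in two ways. H\"older continuity of the derivative turns the compact part of the superrigidity cocycle into a continuous isometric cocycle. H\"older continuity of the second derivative then gives an invariant connection. A $C^1$ action has no bounded distortion and does not act on connections, so neither step is available. Instead we change the smooth structure of $M$. We construct a new one in which the action and its stable and unstable bundles are $C^\infty$.

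We need the invariant measure for cocycle superrigidity and for recurrence, and we have not been able to remove it. The following is the $C^1$ counterpart of \cite[Question~1.2]{LM}.

\begin{question}
Does every $C^1$ Anosov action of $\Gamma$ preserve a probability measure of full support?
\end{question}

\subsection{Motivation and history}
The rigidity theory of Anosov lattice actions began on tori, with work of Hurder \cite{Hu}, Katok and Lewis \cite{KL}, and Katok, Lewis and Zimmer \cite{KLZ}. On a given nilmanifold, Margulis and Qian \cite{MQ} proved topological rigidity for volume-preserving actions with a finite orbit. Brown, Rodriguez Hertz and Wang \cite{BRHW} proved topological and $C^\infty$ rigidity there under a lifting hypothesis.

When the manifold is not given, the earlier results assume a special dimension or stronger hyperbolicity. Examples are the theorems of Feres and Labourie \cite{FL} and of Goetze and Spatzier \cite{GS}. The closest result in class $C^1$ is due to Lee \cite{Le}. He treats volume-preserving actions of lattices in $\SL(n,\Rbb)$, $\mathrm{Sp}(2n,\Rbb)$ and $\mathrm{SO}(n,n)$ in the dimension of the defining representation. For smooth actions, Brown and Lee \cite{BrL} removed the volume in most of the special linear and symplectic cases. Homogeneous structures are also built from higher-rank dynamics in \cite{SV,DSVX}, and for real-analytic actions in \cite{RHW}.

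Our first step is due to Lee and Maldonado \cite[\S3]{LM}, who build on \cite{KLZ,Le}. They observed that the stable projections of the conjugates of one Anosov element generate a continuous family of representations of $G$ on the tangent spaces. Our last step is a theorem of Benoist and Labourie \cite{BL}. In between we adapt two classical methods of elliptic theory. One is the excess decay method of De Giorgi and Campanato (see \cite{Gi}). The other is Malgrange's proof of the Newlander--Nirenberg theorem \cite{Ma}, which Hill and Taylor \cite{HT} extended to rough structures. The new point is that integrability of all the stable and unstable bundles is an elliptic condition, and that hyperbolicity lets us use this condition when the bundles are merely continuous.

\subsection{Outline of proof and standing assumptions}
We may replace $G$ by its universal cover and $\Gamma$ by its preimage.

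\begin{setting}[Standing assumptions]\label{setting}\leavevmode
\begin{enumerate}
\item $G$ is simply connected, its Lie algebra $\glie$ is simple of real rank at least two, and $\Gamma<G$ is a lattice.
\item $M$ is closed and connected of dimension $d>0$, with a smooth Riemannian metric. We put $V=\Rbb^d$.
\item $\alpha$ is a $C^1$ action preserving a probability measure $\mu$ of full support, and $\alpha(\gamma_0)$ is Anosov. We often write $\gamma$ for $\alpha(\gamma)$.
\item $\Scal\subset\Gamma$ is the set of conjugates of $\gamma_0$ and $\gamma_0^{-1}$. For $\delta\in\Scal$, $Q_\delta(x)$ is the projection of $T_xM$ onto the stable space of $\delta$ along its unstable space.
\end{enumerate}
\end{setting}

\textbf{\S\ref{sec3}. The module structure $J$.} Each $T_xM$ is a $G$-module, continuously in $x$ and equivariantly under $\Gamma$.

\textbf{\S\ref{sec4}. The linearized integrability equations.} Consider a first-order perturbation of the constant module structure on $V$ that keeps all stable bundles integrable. We show that it satisfies an elliptic system, modulo changes of coordinates. This is a statement in representation theory.

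\textbf{\S\ref{sec5}. Decay of the excess.} The excess $e(r)$ measures, in $L^p$, how nearly a ball of radius $r$ admits coordinates whose derivative is a module map. Continuity gives only $e(r)\to0$. Hyperbolicity forces the normalized error to satisfy the equations of \S\ref{sec4} asymptotically. It follows that $e(r)=O(r^a)$ for all $a<1$.

\textbf{\S\ref{sec6}. A new atlas.} We patch these approximate coordinates over all scales. In the resulting charts the action is $C^{1.8}$ and the module structure is $C^{0.8}$.

\textbf{\S\ref{sec7}. Smoothness.} After one more change of coordinates, elliptic regularity makes both of them $C^\infty$.

\textbf{\S\ref{sec8}. The conjugacy.} A smooth module structure has a canonical connection, so \cite{BL} applies. Finally we compare the two smooth structures.

\section{Preliminaries}\label{sec2}

\subsection{Lie groups and lattices}\label{sec21}
A \textbf{module} is a finite-dimensional representation of $G$. Every module comes from an algebraic representation of the simply connected algebraic group $\mathbf G$ with Lie algebra $\glie$. The image of $\Gamma$ is Zariski dense in $\mathbf G$, by Borel's theorem. Let $\exp H_0$, with $H_0\in\glie$, be the hyperbolic part of the image of $\gamma_0$. If $\rho(\gamma_0)$ is hyperbolic in a module $(V,\rho)$, then its stable and unstable spaces are the sums of the negative and of the positive eigenspaces of $d\rho(H_0)$. We give each module an inner product for which $\rho(G)$ is closed under transposition.

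For modules $E,E'$ and $L\in\Hom(E,E')$ we write
\[
L=L^\circ+L^\perp ,
\]
where $L^\circ\in\Hom_G(E,E')$ and $L^\perp$ lies in the unique invariant complement. This decomposition commutes with composition by module maps on either side. It depends smoothly on the two module structures, within fixed isomorphism classes. In particular, two nearby isomorphic module structures on one space are intertwined by $\id^\circ$, which is close to $\id$.

\subsection{Cocycle superrigidity}
We use Zimmer's theorem in the following form; see also \cite[\S2]{LM}.

\begin{theorem}[\cite{FM}]\label{zimmer}
Let $\nu$ be an ergodic invariant probability measure for a $C^1$ action of $\Gamma$ on $M$. There are a representation $\rho\colon G\to\GL(V)$, measurable frames $B_x\colon V\to T_xM$, and a cocycle $\kappa$ with values in a compact group centralizing $\rho(G)$, such that
\[
D_x\gamma\,B_x=B_{\gamma x}\,\rho(\gamma)\kappa(\gamma,x)
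\]
for all $\gamma\in\Gamma$ and $\nu$-almost every $x$.
\end{theorem}

\subsection{Anosov diffeomorphisms}
The stable manifolds of a $C^r$ Anosov diffeomorphism are uniformly $C^r$ for $r\ge1$, and its splitting is H\"older for $r>1$. If it preserves a probability measure of full support on a connected manifold, then it is transitive, by the spectral decomposition. A homeomorphism that conjugates two affine Anosov maps of infranilmanifolds is affine \cite{Fr,Wa}.

\begin{theorem}[\cite{BL}]\label{BL}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold. Suppose that $E^s$ and $E^u$ are $C^\infty$ and that $f$ preserves a $C^\infty$ affine connection. Then $f$ is $C^\infty$ conjugate to an affine map of an infranilmanifold.
\end{theorem}

\subsection{Elliptic operators}
An operator is \textbf{elliptic} if its principal symbol is injective at every real $\xi\ne0$. For nonintegral $\sigma$, $C^\sigma$ is the usual H\"older class. We use the following standard facts, in which $1<p<\infty$; see \cite{Ne} for the first and \cite{Ta} for the others.
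\begin{itemize}
\item[(E1)] On a bounded convex domain, a function $w\in L^p$ with mean zero satisfies $\|w\|_{L^p}\le C\|Dw\|_{W^{-1,p}}$.
\item[(E2)] Let $\Ecal$ be elliptic of order one with constant coefficients, and let $B'\Subset B$ be balls. Then
\[
\|w\|_{L^p(B')}\le C\big(\|\Ecal w\|_{W^{-1,p}(B)}+\|w\|_{W^{-1,p}(B)}\big).
\]
If $\Ecal w=0$, then $\|w\|_{C^1(B')}\le C\|w\|_{L^p(B)}$.
\item[(E3)] Let $w\in C^\sigma$, $\sigma>1$, solve $\sum_kA_k(x,w)\partial_kw=0$. If the $A_k$ are smooth and the system is elliptic along $w$, then $w\in C^\infty$.
\end{itemize}

\begin{lemma}\label{LP}
Let $w$ be a continuous vector-valued function on an open set $O\subset V$. For $x\in O$ let $\Ecal_x$ be a homogeneous constant coefficient operator of order $k$, taken from a compact family of elliptic operators. Let $\sigma>0$ be nonintegral. Suppose that
\begin{equation}\label{eq:LP}
\Big|\int\big\langle w(x+Rz),\Ecal_x^*\phi(z)\big\rangle\,dz\Big|\le CR^\sigma\|\phi\|_{C^k}
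\end{equation}
for all small $R$ and all test functions $\phi$ supported in the unit ball, locally uniformly in $x$. Then $w\in C^\sigma_{\mathrm{loc}}(O)$.
\end{lemma}

\begin{proof}
The statement is local, so we may cut $w$ off and assume it bounded on $V$. Let $\psi$ be a vector-valued Schwartz function whose Fourier transform is supported in an annulus. The symbol of $\Ecal_x^*$ has a smooth right inverse there. Hence $\psi=\Ecal_x^*\phi_x$ for a bounded family of Schwartz functions $\phi_x$. Write $\phi_x=\sum_{m\ge0}\phi_{x,m}$, where $\phi_{x,m}$ is supported in $\{|z|<2^m\}$ and has $C^k$ norm $O(2^{-mN})$ for every $N$. Apply \eqref{eq:LP} with $R=2^mr$ as long as this is small, and use boundedness of $w$ for the other terms. We obtain
\[
\Big|\int\langle w(x+rz),\psi(z)\rangle\,dz\Big|\le C_\psi r^\sigma .
\]
This is the Littlewood--Paley criterion for $w\in C^\sigma_{\mathrm{loc}}$.
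\end{proof}

\section{The continuous module structure $J$}\label{sec3}

The goal of this section is the following form of a construction from \cite[\S3]{LM}. We include the proof because $\mu$ need not be ergodic.

\begin{theorem}\label{module}
In Setting~\ref{setting} there are a representation $\rho\colon G\to\GL(V)$ with $\rho(\gamma_0)$ hyperbolic, and a continuous family of representations $J_x\colon G\to\GL(T_xM)$ isomorphic to $\rho$, with the following properties.
\begin{enumerate}
\item $D_x\gamma\,J_x(g)=J_{\gamma x}(\gamma g\gamma^{-1})\,D_x\gamma$ for $\gamma\in\Gamma$ and $g\in G$.
\item For $\delta\in\Scal$, every module isomorphism $V\to T_xM$ carries the stable projection $P_\delta$ of $\rho(\delta)$ to $Q_\delta(x)$.
\end{enumerate}
\end{theorem}

The next lemma is \cite[Proposition~3.5]{LM}; we give a different proof. Write $P^g=\rho(g)P_{\gamma_0}\rho(g)^{-1}$.

\begin{lemma}\label{algebra}
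If $\rho(\gamma_0)$ is hyperbolic, then the unital algebra $\Acal$ generated by the $P_\delta$, $\delta\in\Scal$, is the linear span of $\rho(G)$. It is semisimple.
\end{lemma}

\begin{proof}
Each $P_\delta$ is a polynomial in $\rho(\delta)$, which gives one inclusion. By Zariski density, $\rho(G)$ normalizes $\Acal$. Thus $\Acal$ is generated by all the $P^g$. Some $P^g$ is symmetric, so $\Acal$ is closed under transposition and hence semisimple. Its derivations are inner. Therefore $d\rho=\rho_1+\rho_2$, where $\rho_1,\rho_2$ are representations of $\glie$, $\rho_1(\glie)\subset\Acal$, and $\rho_2(\glie)$ commutes with $\Acal$. We must show that $\rho_2=0$.

Write an isotypic component of $V_\Cbb$ under $\Acal_\Cbb$ as $U\otimes L$. Here $\Acal_\Cbb$ acts irreducibly on $U$, and $\rho_2$ acts on $L$. On this component $P_{\gamma_0}=P\otimes1$. We have $P\neq0,1$, because $d\rho(H_0)$ is invertible and traceless there. By irreducibility, $P$ does not commute with $\rho_1(\glie)$. So some eigenvector of $\ad H_0$ has a nonzero block between $\operatorname{im}P$ and $\ker P$. Let $m$ be the largest eigenvalue of $\ad H_0$. It follows that $\rho_1(H_0)$ has eigenvalues $a$ on $\operatorname{im}P$ and $b$ on $\ker P$ with $b-a\le m$. For any eigenvalues $t,t'$ of $\rho_2(H_0)$ on $L$ we have $a+t'<0<b+t$, so $t'-t<m$. Hence the $m$-eigenspace of $\ad H_0$ acts trivially on $L$. Since $\glie$ is simple, all of $\glie$ does.
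\end{proof}

\begin{proof}[Proof of Theorem~\ref{module}]
Apply Theorem~\ref{zimmer} to an ergodic component of $\mu$. Almost every $\gamma_0$-orbit returns infinitely often, in both directions, to a set where $B^{\pm1}$ is bounded. An eigenvalue of $\rho(\gamma_0)$ of modulus one would give a nonzero tangent vector that stays bounded along these times. This is impossible for an Anosov map. The same reasoning shows that $B_x$ maps stable vectors to stable vectors and unstable vectors to unstable ones. Thus $Q_\delta(x)=B_xP_\delta B_x^{-1}$ for all $\delta\in\Scal$ and almost every $x$.

For each of the finitely many classes of $d$-dimensional $\rho$ with $\rho(\gamma_0)$ hyperbolic, let $M_\rho$ be the set of $x$ such that the family $(Q_\delta(x))_\delta$ is conjugate to $(P_\delta)_\delta$. A module over a semisimple algebra is determined by its character. So $x\in M_\rho$ exactly when $P_\delta\mapsto Q_\delta(x)$ extends to a trace-preserving homomorphism $\Acal\to\End(T_xM)$. This is a closed condition. Two of the sets $M_\rho$ are equal or disjoint, and their union has full measure. Since $\mu$ has full support and $M$ is connected, $M=M_\rho$ for some $\rho$.

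Let $J_x(g)$ be the image of $\rho(g)\in\Acal$ under this homomorphism. It is a fixed polynomial in finitely many $Q_\delta(x)$, so it is continuous. Property (2) holds by construction. Property (1) holds because $D_x\gamma$ conjugates $Q_\delta(x)$ to $Q_{\gamma\delta\gamma^{-1}}(\gamma x)$.
\end{proof}

\section{The linearized integrability equations}\label{sec4}

Fix $\rho$ as in Theorem~\ref{module}. It has no nonzero invariant vector. Put $\clie=\End_G(V)$. The decomposition $\End V=\clie\oplus\clie^\perp$ of \S\ref{sec21} is orthogonal. By Lemma~\ref{algebra}, $\clie$ is the commutant of the $P_\delta$. Neither $\clie$ nor $\clie_\Cbb$ contains an element of rank one.

For $w\colon V\to V$ put $\db_0w=(Dw)^\perp$. View a function $j\colon V\to\End V$ as a $V$-valued $1$-form, and put
\[
(\Fcal_\delta j)(v,v')=(1-P_\delta)\,dj(P_\delta v,P_\delta v'),\qquad
\dv j=\sum_k(\partial_kj)e_k ,
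\]
where $(e_k)$ is an orthonormal basis. The equation $\Fcal_\delta j=0$ is the linearized Frobenius condition for the distribution $(1+j)P_\delta V$. The operator $\Fcal_\delta$ sees only the block $(1-P_\delta)jP_\delta$, and it differentiates only along $P_\delta V$. This block vanishes on $\clie$, so
\begin{equation}\label{eq:complex}
\Fcal_\delta\db_0w=\Fcal_\delta Dw=0 .
\end{equation}

\begin{theorem}\label{elliptic}
There is a finite set $\Scal_0\subset\Scal$ such that $\Ecal=\big((\Fcal_\delta)_{\delta\in\Scal_0},\dv\big)$ is elliptic on $\clie^\perp$-valued functions.
\end{theorem}

\subsection{The symbol}

\begin{proposition}\label{symbol}
Let $0\ne\xi\in V^*$ and $S\in\End V$. Suppose that
\begin{equation}\label{eq:symbol}
\xi(v)Sv'-\xi(v')Sv\in E\qquad(v,v'\in E)
\end{equation}
for every $E=P_\delta V$, $\delta\in\Scal$. Then $S\in\clie+V\otimes\xi$.
\end{proposition}

\begin{proof}
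By Zariski density, \eqref{eq:symbol} holds for the image and the kernel of every $P^g$, $g\in\mathbf G(\Cbb)$. We complexify all spaces and prove the statement for complex $\xi$ and $S$. Fix a Cartan subalgebra containing $H_0$, with Weyl group $W$, and a corresponding Borel subgroup, with nilradical $\nlie$. The simple factors of $\glie_\Cbb$ have a common rank $q\ge2$. The weights of an irreducible summand $U$ of $V$ span a space of dimension at least $q$, and their sum with multiplicities is zero. Hence
\begin{equation}\label{eq:weights}
\dim U\ge q+1,\quad\text{and the weights of $U$ lie on no affine line.}
\end{equation}
A subspace invariant under all $P^g$ is a submodule, and a map intertwining all $P^g$ is a module map.

\smallskip\noindent\textbf{Step 1: reduction to weight vectors.}
Suppose that the statement fails. The spaces $\End V/(\clie\oplus V\otimes\xi)$ form a vector bundle over $\mathbb P(V^*)$. Every element of $\clie\oplus V\otimes\xi$ satisfies \eqref{eq:symbol}. So the counterexamples form a nonempty closed invariant subvariety of the projectivized bundle. By the Borel fixed point theorem we may assume that $\xi$ is a highest weight vector, that $S$ is a weight vector of some weight $\nu$, and that $[\nlie,S]\subset\clie+V\otimes\xi$.

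Write $V=U\oplus V'$ with $U$ irreducible and $\xi|_{V'}=0$. Let $u_0\in U$ be a lowest weight vector, of weight $\lambda_0$. Then $F:=U\cap\ker\xi=\nlie U$. For generic $g$, $\xi$ is nonzero on both $P^gU$ and $(1-P^g)U$. For these $g$, \eqref{eq:symbol} says that
\begin{equation}\label{eq:generic}
S(E\cap\ker\xi)\subset E\qquad\text{for }E=\operatorname{im}P^g,\ \ker P^g .
\end{equation}
In particular $S|_{V'}$ is a module map. Projecting to a suitable irreducible summand $U'$, we may replace $S$ by a map $U\to U'$ that has all the above properties and does not lie in $\Hom_G(U,U')+U'\otimes\xi$.

For a simple root $\beta$, let $X_\beta$ be a root vector. Let $U_\beta$ be the sum of the weight spaces of $U$ whose weights are off the line $\lambda_0+\Cbb\beta$. Then $0\ne U_\beta\subset F$, by \eqref{eq:weights}.

\smallskip\noindent\textbf{Step 2: $S|_F$ commutes with $\nlie$.}
We have $[X_\beta,S]=c+v\otimes\xi$ with $c\in\Hom_G(U,U')$. If $c\ne0$, identify $U'$ with $U$ so that $c=1$. Both $U_\beta$ and the sum of the other weight spaces are $X_\beta$-invariant. Taking the trace of the $U_\beta$-block gives $0=\dim U_\beta$, which is false. So $c=0$.

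\smallskip\noindent\textbf{Step 3: $S|_F$ is injective or onto $U'$.}
Let $K=F\cap\ker S$ and $I=S(F)\ne0$. For generic $g$ the space $F_g=(F\cap\operatorname{im}P^g)\oplus(F\cap\ker P^g)$ has codimension one in $F$. On it, $S$ commutes with $P^g$, by \eqref{eq:generic}. If $K\subset F_g$, then $K$ is $P^g$-invariant. Otherwise $I=S(F_g)$, and $I$ is $P^g$-invariant. Both conclusions are closed conditions on $g$, so one of them holds for all $g$. Thus $K=0$ or $I=U'$.

\smallskip\noindent\textbf{Step 4: we may take $S$ injective and commuting with $\nlie$ on $U$.}
By Step 2, $z(X)=S(Xu_0)$ is a cocycle $\nlie\to U'$. It is a weight vector, and its values generate the $\nlie$-module $I$. Let $\lambda'$ be the highest weight of $U'$. By Kostant's theorem \cite{Ko}, $H^1(\nlie,U')$ has a basis represented by cocycles $z_\beta$, one for each simple root. Here $z_\beta$ sends $X_\beta$ to a vector of weight $s_\beta\lambda'$ and kills the other root vectors. The weights $s_\beta\lambda'-\beta$ of these cocycles are distinct and are not weights of $U'$. So if $z$ is not a coboundary, it is a nonzero multiple of some $z_\beta$. In that case the weights of $I$ lie on $\lambda'+\Cbb\beta=\lambda_0+\nu+\Cbb\beta$. Then $I\ne U'$ and $K\supset U_\beta$, contrary to Step 3.

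Hence $z(X)=Xv$ for a vector $v$ of weight $\lambda_0+\nu$. Redefine $Su_0=v$, which changes $S$ by an element of $U'\otimes\xi$. Now $S$ commutes with $\nlie$ on $U$. Therefore $I\subset\nlie U'\neq U'$, and $K=0$. The kernel of $S$ is $\nlie$-invariant and misses the highest weight line, which lies in $F$. So $S$ is injective.

\smallskip\noindent\textbf{Step 5: the contradiction.}
Let $H_1\in WH_0$ and $H_2\in-WH_0$ be antidominant. Among the weights of $U$, $\lambda_0$ takes the largest value on $H_i$, and this value is positive. Apply \eqref{eq:symbol} with $v=u_0$ to the sum of the positive eigenspaces of $H_i$. Since $S$ is injective, every weight $\lambda\ne\lambda_0$ of $U$ satisfies
\begin{equation}\label{eq:cross}
\lambda(H_i)>0\quad\Longrightarrow\quad(\lambda+\nu)(H_i)>0 .
\end{equation}
Call $i$ good if $(\lambda_0+\nu)(H_i)>0$. In that case $S$ maps the positive space of $H_i$ in $U$ into the one in $U'$. These spaces are invariant under the opposite Borel subgroup $B^-$, $S$ commutes with $\exp\nlie$, and $(\exp\nlie)B^-$ is dense. So $S$ respects all their translates. If both indices were good, $S$ would be a module map.

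By symmetry, assume that $1$ is not good. By \eqref{eq:cross}, $\lambda_0$ is then the only weight of $U$ that is positive on $H_1$. Put $n=\dim U$. The positive space of $H_2$ has dimension $n-1\ge2$, so $2$ is good, again by \eqref{eq:cross}. Since $-WH_1=WH_2$, we obtain $(w\lambda+\nu)(wH_1)<0$ for all $w\in W$ and all weights $\lambda\ne\lambda_0$. Averaging over $\lambda$, with multiplicities, gives
\[
\nu(wH_1)<\frac{\lambda_0(H_1)}{n-1}\qquad(w\in W).
\]
A convex body $\Omega\subset\Rbb^q$ with centroid $0$ satisfies $-\Omega\subset q\Omega$, by Minkowski's theorem. Applying this in each simple factor, we see that $-\nu/q$ lies in the convex hull of $W\nu$. By \eqref{eq:weights},
\[
-\nu(H_1)<\frac{q}{n-1}\lambda_0(H_1)\le\lambda_0(H_1).
\]
So $1$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{elliptic}]
Choose a finite set $\Scal_0$ such that the $\Fcal_\delta$ with $\delta\in\Scal_0$ span all the $\Fcal_\delta$. Let $S\in\clie^\perp$ lie in the kernel of the symbol of $\Ecal$ at $\xi\ne0$. By Proposition~\ref{symbol}, $S=(v\otimes\xi)^\perp$ for some $v$. The symbol of $\dv$ gives $S\xi=0$, where we identify $V^*$ with $V$. Hence $|S|^2=\langle S,v\otimes\xi\rangle=\langle S\xi,v\rangle=0$.
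\end{proof}

\subsection{A Korn inequality}
We write $\langle\cdot\rangle$ for the mean value over a domain.

\begin{lemma}\label{korn}
A bilinear map $B\colon V\times V\to V$ that is a module map in each variable is zero. On a bounded convex domain, for $1<p<\infty$ and $w\in W^{1,p}$,
\begin{equation}\label{eq:korn}
\|Dw\|_{L^p}\le C\big(\|\db_0w\|_{L^p}+|\langle Dw\rangle^\circ|\big).
\end{equation}
The inequality persists if the coefficients of $\db_0$ are perturbed by a uniformly small amount.
\end{lemma}

\begin{proof}
For $X,Y\in d\rho(\glie)$ we have $XYB(u,v)=B(Xu,Yv)=YXB(u,v)$. Since $\glie=[\glie,\glie]$, the values of $B$ are invariant vectors, hence zero. Applied to symmetric $B$, this shows that $D^2w$ is a fixed linear function of $D\db_0w$. By (E1), $\|Dw-\langle Dw\rangle\|_{L^p}\le C\|\db_0w\|_{L^p}$. Also $\langle Dw\rangle^\perp=\langle\db_0w\rangle$. This proves \eqref{eq:korn}. A small perturbation is absorbed in the left side.
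\end{proof}

\section{Decay of the excess}\label{sec5}

Choose $\lambda<1<L$ such that every $\delta\in\Scal_0$ is Anosov with rate $\lambda$ and satisfies $\|D\delta^{\pm1}\|\le L$. Fix a finite $p>d$ with
\begin{equation}\label{eq:p}
\lambda^2L^{2d/p}<1 .
\end{equation}
From now on $L^p$ norms are taken for normalized volume. We identify the ball $B(x,r)\subset M$ with a ball in $T_xM$ by $\exp_x$. The norm and the mean on it are $\|\cdot\|_{x,r}$ and $\langle\cdot\rangle_{x,r}$. The symbol $o(1)$ denotes a quantity that tends to zero with the radius, uniformly in the center.

For a map $u$ from an open subset of $M$ to a module, define
\[
\db u(y)=(D_yu)^\perp ,
\]
using the module structure $J_y$ on $T_yM$. This is a linear operator with continuous coefficients. Call an isomorphism $A$ between the underlying spaces of two modules \textbf{$\gamma$-twisted} if $Ag=\gamma g\gamma^{-1}A$ for $g\in G$. By Theorem~\ref{module}, each $D_y\gamma$ is $\gamma$-twisted. Hence for $\gamma$-twisted $A$,
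\begin{equation}\label{eq:natural}
\db(A^{-1}u\circ\gamma)=A^{-1}(\db u\circ\gamma)\,D\gamma .
\end{equation}
Define the \textbf{excess} by
\[
e(x,r)=\inf\big\{\|\db u\|_{x,r}:u\in W^{1,p}(B(x,r),T_xM),\ \langle Du\rangle_{x,r}^\circ=\id\big\},
\]
and put $e(r)=\sup_xe(x,r)$. For small $r$, \eqref{eq:korn} holds for $\db$ on $B(x,r)$ with a uniform constant. So the infimum is attained, and we fix a minimizer $u_{x,r}$. Comparing it with $\exp_x^{-1}$ and applying \eqref{eq:korn} to the difference, we find
\begin{equation}\label{eq:small}
e(r)=o(1),\qquad \|Du_{x,r}-\id\|_{x,r}=o(1).
\end{equation}

\begin{theorem}\label{decay}
For every $a<1$ we have $e(r)=O(r^a)$.
\end{theorem}

\subsection{Rescaling}
Take any sequences $x_n\to x$ and $r_n\to0$, and put $\eps_n=e(r_n)+r_n$. In this section $C$ does not depend on these sequences. Choose module isomorphisms $b_n\colon V\to T_{x_n}M$ with $\|b_n^{\pm1}\|\le C$ that converge to some $b$. Use the coordinates $z\mapsto\exp_{x_n}(r_nb_nz)$. In them, $\db$ becomes an operator $\db_n$ on $V$-valued maps. Its coefficients converge to those of $\db_0$, uniformly on bounded sets. The maps $u_n=r_n^{-1}b_n^{-1}u_{x_n,r_n}$ are defined on a fixed ball about $0\in V$. There
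\[
Du_n\to\id\ \text{ in }L^p,\qquad j_n:=\eps_n^{-1}\db_nu_n\ \text{ satisfies }\ \|j_n\|_{L^p}\le C .
\]

\begin{lemma}\label{slab}
There is a ball $B$ about $0$, independent of the sequences, such that $\Fcal_\delta j_n\to0$ in $W^{-1,p}(B)$ for every $\delta\in\Scal_0$.
\end{lemma}

\begin{proof}
Put $P=P_\delta$ and $P'=1-P$. Fix small cubes $D^s\subset PV$ and $D^u\subset P'V$ centered at $0$. Given $N\geq1$, cut $D^u$ into congruent cubes $Q$ whose sides are shorter by a factor between $L^N$ and $2L^N$. Consider one slab $\Sigma=D^s\times Q$, and put $A=D_x\delta^N\circ b$. If $D^s$ and $D^u$ are small enough, independently of $N$, then
\[
\operatorname{diam}A\Sigma<\tfrac12,\qquad \operatorname{vol}A\Sigma\ge C^{-1}L^{-2dN}.
\]
Keep $N$ fixed and let $n\to\infty$. Since $\delta^N$ is $C^1$, its rescaled derivative converges to $A$ uniformly on $\Sigma$. So for large $n$ it maps the slab into a ball $B(y_n,r_n)$, with $y_n\to\delta^Nx$. Choose $\delta^N$-twisted maps $A_n\colon V\to T_{y_n}M$ converging to $A$. On $\Sigma$ put
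\[
v_n=r_n^{-1}A_n^{-1}\,u_{y_n,r_n}\circ\delta^N .
\]
By \eqref{eq:natural} and \eqref{eq:small}, $Dv_n\to\id$ in $L^p(\Sigma)$, and $\eps_n^{-1}\db_nv_n$ is bounded in $L^p(\Sigma)$. This bound depends on $N$. However, $\|AP\|$ and $\|P'A^{-1}\|$ are at most $C\lambda^N$. Restricting a normalized norm from the ball to the image of the slab costs a factor of at most $CL^{2dN/p}$. Therefore
\begin{equation}\label{eq:block}
\limsup_n\ \eps_n^{-1}\|P'(\db_nv_n)P\|_{L^p(\Sigma)}\le C(\lambda^2L^{2d/p})^N ,
\end{equation}
with $C$ independent of $N$.

We now compare $u_n$ with $v_n$. Taking means over $\Sigma$, put
\[
c_n=\langle Du_n\rangle^\circ\big(\langle Dv_n\rangle^\circ\big)^{-1}\in\clie,\qquad
w_n=\eps_n^{-1}(u_n-c_nv_n).
\]
Then $c_n\to\id$, $\langle Dw_n\rangle^\circ=0$, and $\db_nw_n$ is bounded in $L^p(\Sigma)$. By Lemma~\ref{korn}, $Dw_n$ is bounded too. Hence
\[
j_n-\db_0w_n-\eps_n^{-1}\db_nv_n\longrightarrow0\quad\text{in }L^p(\Sigma).
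\]
Put $k_n=P'(j_n-\db_0w_n)P$. By \eqref{eq:complex}, $\Fcal_\delta j_n=\Fcal_\delta k_n$ on $\Sigma$. Moreover $\limsup\|k_n\|_{L^p(\Sigma)}$ is bounded by the right side of \eqref{eq:block}.

Define $k_n$ in this way on each of the finitely many slabs. Since $\Fcal_\delta$ differentiates only along $PV$, their common faces contribute nothing, and $\Fcal_\delta j_n=\Fcal_\delta k_n$ on all of $D^s\times D^u$. Thus
\[
\limsup_n\|\Fcal_\delta j_n\|_{W^{-1,p}(D^s\times D^u)}\le C(\lambda^2L^{2d/p})^N .
\]
Let $N\to\infty$ and use \eqref{eq:p}.
\end{proof}

\subsection{Proof of Theorem~\ref{decay}}
Let $j_n'$ be the projection of $j_n$ to $\clie^\perp$. Since the coefficients of $\db_n$ converge, $j_n-j_n'\to0$ in $L^p$. The operator $\dv\db_0=-\db_0^*\db_0$ is elliptic, because $\clie$ has no element of rank one. By the Calder\'on--Zygmund inequality there are $\zeta_n$ with $\|D\zeta_n\|_{L^p(B)}\le C$ and $\dv\db_0\zeta_n=\dv j_n'$ on $B$.

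Put $\eta_n=j_n'-\db_0\zeta_n$. By \eqref{eq:complex} and Lemma~\ref{slab}, $\Ecal\eta_n\to0$ in $W^{-1,p}(B)$. Pass to a subsequence that converges weakly in $L^p(B)$ to some $\eta$. Then $\Ecal\eta=0$, and $\eta_n\to\eta$ in $W^{-1,p}(B)$. By Theorem~\ref{elliptic} and (E2),
\[
\eta_n\to\eta\ \text{ in }L^p(\tfrac12B),\qquad \|\eta\|_{C^1(\frac12B)}\le C .
\]
The maps $\tilde u_n(z)=u_n(z)-\eps_n\big(\zeta_n(z)+\eta(0)z\big)$ therefore satisfy
\[
D\tilde u_n\to\id,\qquad \eps_n^{-1}\db_n\tilde u_n\to\eta-\eta(0)\qquad\text{in }L^p(\tfrac12B).
\]
Fix a small $\tau>0$. After undoing the rescaling and composing with module maps that tend to the identity, the $\tilde u_n$ are admissible in the definition of $e(x_n,\tau r_n)$. So $\limsup e(x_n,\tau r_n)/\eps_n\le C\tau$ along the subsequence, with $C$ independent of $\tau$.

The sequences were arbitrary and $M$ is compact. Hence, with a larger $C$,
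\[
e(\tau r)+\tau r\le C\tau\,(e(r)+r)
\]
for all $r$ below a threshold that depends on $\tau$. Choose $\tau$ with $C\tau\le\tau^a$ and iterate.\qed

\section{A new atlas and the H\"older module structure $\widehat J$}\label{sec6}

We now know that $\|\db u_{x,r}\|_{x,r}\le Cr^{0.99}$. In this section we assemble the maps $u_{x,r}$ into charts. The numerical exponents below have no special meaning.

\begin{theorem}\label{atlas}
The topological manifold $M$ has a $C^{1.8}$ atlas with the following properties. We write $\widehat M$ for $M$ with this atlas.
\begin{enumerate}
\item The charts lie in $W^{1,p}_{\mathrm{loc}}$. They and their inverses are locally H\"older with every exponent less than $1$.
\item The action is $C^{1.8}$ on $\widehat M$, and $\gamma_0$ is Anosov on $\widehat M$.
\item $T\widehat M$ has a $C^{0.8}$ module structure $\widehat J$ that satisfies the conclusions of Theorem~\ref{module} on $\widehat M$, with the same $\rho$.
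\end{enumerate}
\end{theorem}

\subsection{Approximate derivatives}
For a vector-valued $w\in W^{1,p}(B(x,r))$ put
\[
\ell_{x,r}(w)=\langle Dw\rangle_{x,r}\langle Du_{x,r}\rangle_{x,r}^{-1},\qquad
\Delta_{x,r}(w)=\big\|D\big(w-\ell_{x,r}(w)u_{x,r}\big)\big\|_{x,r}.
\]
Thus $\ell_{x,r}(w)$ is a linear map on $T_xM$ that depends linearly on $w$, and $\Delta_{x,r}$ is a seminorm. Both are bounded by $C\|Dw\|_{x,r}$. By \eqref{eq:small}, for any constant linear map $T$,
\begin{equation}\label{eq:const}
\Delta_{x,r}(w)\le C\|Dw-T\|_{x,r}+o(1)|T| .
\end{equation}
In expressions such as $\id+o(1)$, nearby tangent spaces are identified by parallel transport.

\begin{lemma}\label{compare}
Fix $\gamma\in\Gamma$ and $\tau>0$. Suppose that $r$ is small, $s\ge\tau r$, and $\gamma B(y,s)\subset B(x,r)$. There is a module isomorphism $c=\id+o(1)\colon T_{\gamma y}M\to T_xM$ such that, for every $w$,
\[
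\Delta_{y,s}(w\circ\gamma)+\big|\ell_{y,s}(w\circ\gamma)-\ell_{x,r}(w)\,c\,D_y\gamma\big|
\le C_{\gamma,\tau}\big(\Delta_{x,r}(w)+r^{0.99}|\ell_{x,r}(w)|\big).
\]
\end{lemma}

\begin{proof}
The contribution of $w-\ell_{x,r}(w)u_{x,r}$ is at most $C\Delta_{x,r}(w)$. So it suffices to treat $w=u_{x,r}$. Choose a module isomorphism $c_0=\id+o(1)\colon T_{\gamma y}M\to T_xM$, and put $v=(c_0D_y\gamma)^{-1}u_{x,r}\circ\gamma$. By \eqref{eq:natural}, $\|\db v\|_{y,s}\le Cr^{0.99}$. By \eqref{eq:small}, $c_1=\langle Dv\rangle^\circ_{y,s}$ is $\id+o(1)$. Lemma~\ref{korn} gives $\|D(v-c_1u_{y,s})\|_{y,s}\le Cr^{0.99}$. Take $c=c_0(D_y\gamma)c_1(D_y\gamma)^{-1}$.
\end{proof}

Call $w\in W^{1,p}_{\mathrm{loc}}$ \textbf{regular} if $\Delta_{y,r}(w)=O(r^{0.9})$, locally uniformly in $y$. For such $w$, Lemma~\ref{compare} with $\gamma=1$ gives
\begin{equation}\label{eq:halve}
\ell_{y,r/2}(w)=\ell_{y,r}(w)(\id+o(1))+O(r^{0.9}).
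\end{equation}
Hence $|\ell_{y,r}(w)|=O(r^{-\eps})$ for every $\eps>0$. Call a regular map $w$ a \textbf{regular chart} if, in addition, $\ell_{y,r}(w)$ is invertible for small $r$ and $|\ell_{y,r}(w)^{-1}|=O(r^{-\eps})$ for every $\eps>0$, locally uniformly.

\subsection{Existence of regular charts}

\begin{lemma}\label{exist}
Every $x_0\in M$ lies in the domain of a regular chart.
\end{lemma}

\begin{proof}
We choose first a small $\tau$ and then a small $r_0$. The constants $C$ depend on neither, the constants $C_\tau$ do not depend on $r_0$, and $o(1)$ tends to zero with $r_0$ for fixed $\tau$. Put $r_n=\tau^nr_0$ and $O_n=B(x_0,(r_0+r_n)/2)$. We construct maps $w_n\colon O_n\to T_{x_0}M$, starting from $w_0=u_{x_0,r_0}$. Let $\Delta_n$ and $\Lambda_n$ be the suprema of $\Delta_{y,4r_{n+1}}(w_n)$ and $|\ell_{y,4r_{n+1}}(w_n)|$ over the balls $B(y,4r_{n+1})\subset O_n$.

Given $w_n$, write $s=r_{n+1}$. Take a smooth partition of unity $(\phi_i)$ on $O_{n+1}$ subordinate to balls $B(y_i,2s)$ of bounded overlap, with $y_i\in O_{n+1}$ and $|D^k\phi_i|\le Cs^{-k}$ for $k\le2$. On $B(y_i,4s)$ put
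\[
a_i=\ell_{y_i,4s}(w_n)\,u_{y_i,4s}+\text{const},\qquad a_i(y_i)=w_n(y_i).
\]
Define $w_{n+1}=\sum_i\phi_ia_i$. We have $\|D(a_i-w_n)\|_{y_i,4s}\le\Delta_n$, and $|a_i-w_n|\le Cs\Delta_n$ by Morrey's inequality. So on every ball of radius at least $s$ in $O_{n+1}$,
\begin{equation}\label{eq:increment}
|w_{n+1}-w_n|\le Cs\Delta_n,\qquad \|D(w_{n+1}-w_n)\|_{L^p}\le C\Delta_n .
\end{equation}

Consider a ball $B(y,4\tau s)\subset O_{n+1}$. Boundedly many $\phi_i$ meet it, and the corresponding $a_i$ are defined on $B(y,s)$. Fix one of them, say $a$, and put $g_i=a_i-a$. On the small ball,
\[
w_{n+1}=a+\sum_i\phi_ig_i .
\]
By Lemma~\ref{compare}, $\Delta_{y,4\tau s}(a)\le C_\tau s^{0.99}\Lambda_n$ and $\Delta_{y,s}(g_i)\le Cs^{0.99}\Lambda_n$. Also $|g_i|\le Cs\Delta_n$ and $\|Dg_i\|_{y,s}\le C\Delta_n$. By \eqref{eq:small} and Morrey's inequality we can write $g_i=g_i'+g_i''$ on $B(y,s)$, where $g_i'$ is affine and
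\[
s^{-1}|g_i'|+|Dg_i'|\le C\Delta_n,\qquad
s^{-1}|g_i''|+\|Dg_i''\|_{y,s}\le o(1)\Delta_n+Cs^{0.99}\Lambda_n .
\]
The second derivatives of $\phi_ig_i'$ are at most $C\Delta_n/s$. So its first derivative varies by at most $C\tau\Delta_n$ on the small ball. Using \eqref{eq:const} and Lemma~\ref{compare}, we obtain
\begin{align*}
\Delta_{n+1}&\le(C\tau+o(1))\Delta_n+C_\tau r_n^{0.99}\Lambda_n,\\
\Lambda_{n+1}&\le(1+o(1))\Lambda_n+C_\tau\Delta_n .
\end{align*}
Initially $\Delta_0\le C_\tau r_0^{0.99}$ and $\Lambda_0\le2$. Choose $\tau$ with $C\tau\le\frac14\tau^{0.9}$ and $2\tau^{0.09}\le1$. For small $r_0$, induction gives $\Delta_n\le r_n^{0.9}$ and $\Lambda_n\le2^{n+1}$.

By \eqref{eq:increment}, the $w_n$ converge in $W^{1,p}(B(x_0,r_0/2))$ to a map $w$. For $y\in B(x_0,r_0/4)$ we have $\|D(w-w_n)\|_{y,4r_{n+1}}\le Cr_n^{0.9}$. Using Lemma~\ref{compare} for the intermediate radii, we get
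\[
\Delta_{y,r}(w)\le C_\tau r^{0.9}\quad(r\le4r_1),\qquad \ell_{y,4r_1}(w)=\id+o(1).
\]
Let $m_k$ be the smallest singular value of $\ell_{y,r}(w)$ at $r=2^{2-k}r_1$. By \eqref{eq:halve},
\[
m_{k+1}\ge(1-o(1))m_k-C_\tau(2^{-k}r_0)^{0.9}.
\]
For small $r_0$, induction gives $m_k\ge2^{-1-k/2}$. The last term is then negligible compared with $m_k$ as $k\to\infty$, and the factor $1-o(1)$ tends to $1$. Hence $m_k\ge c_\eps2^{-\eps k}$ for every $\eps>0$, and $w$ is a regular chart.
\end{proof}

\subsection{Proof of Theorem~\ref{atlas}}
All estimates are locally uniform, and $\eps>0$ is arbitrary.

\smallskip\noindent\textbf{The charts.}
Let $w$ be a regular chart, and let $r=2d(y,z)$ be small. By Morrey's inequality,
\[
w(z)-w(y)=\ell_{y,r}(w)\big(u_{y,r}(z)-u_{y,r}(y)\big)+O(r^{1.9}).
\]
By \eqref{eq:small}, $|u_{y,r}(z)-u_{y,r}(y)|=(1+o(1))r/2$. Thus
\begin{equation}\label{eq:biholder}
c_\eps\,d(y,z)^{1+\eps}\le|w(z)-w(y)|\le C_\eps\,d(y,z)^{1-\eps}.
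\end{equation}
By invariance of domain, $w$ is a local homeomorphism. Our atlas consists of the injective regular charts. This proves (1).

\smallskip\noindent\textbf{The transition maps.}
Let $w'$ be regular, and put $A_{y,r}=\ell_{y,r}(w')\ell_{y,r}(w)^{-1}$. By Lemma~\ref{compare}, $A_{y,r}$ changes by $O(r^{0.9-\eps})$ when the ball is replaced by a smaller one of comparable radius inside it. Summing over dyadic scales gives a limit $A(y)$ with
\begin{equation}\label{eq:A}
A(y)=A_{y,r}+O(r^{0.9-\eps}),\qquad |A(y)-A(z)|=O(d(y,z)^{0.9-\eps}).
\end{equation}
Since $\|D(w'-A_{y,r}w)\|_{y,r}=O(r^{0.9-\eps})$, Morrey's inequality gives
\[
w'(z)-w'(y)=A(y)\big(w(z)-w(y)\big)+O(d(y,z)^{1.9-\eps}).
\]
By \eqref{eq:biholder}, $w'\circ w^{-1}$ is $C^{1.8}$, with derivative $A(y)$ at $w(y)$. In particular the atlas is $C^{1.8}$.

\smallskip\noindent\textbf{The module structure.}
In the chart $w$ define
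\[
\widehat J_y(g)=\lim_{r\to0}\ell_{y,r}(w)\,J_y(g)\,\ell_{y,r}(w)^{-1}.
\]
The map $c$ in Lemma~\ref{compare} is a module map. So the argument for \eqref{eq:A} shows that the limit exists, with error $O(r^{0.9-\eps})$, and is $C^{0.8}$ in the chart. It is a representation with the character of $\rho$. By \eqref{eq:A} it transforms as a tensor.

\smallskip\noindent\textbf{The action.}
Let $w$ and $w'$ be regular charts near $y$ and $\gamma y$. By Lemma~\ref{compare}, $w'\circ\gamma$ is regular. So $\gamma$ is $C^{1.8}$ on $\widehat M$. By that lemma and \eqref{eq:A}, its derivative in these charts is
\begin{equation}\label{eq:newD}
\widehat D_y\gamma=\ell_{\gamma y,r}(w')\,c\,D_y\gamma\,\ell_{y,r}(w)^{-1}+O(r^{0.9-\eps}),
\end{equation}
where $c=\id+o(1)$ is a module map. Letting $r\to0$ shows that $\widehat D_y\gamma$ is $\gamma$-twisted for $\widehat J$.

It remains to check hyperbolicity. For $\delta\in\Scal$, let $\widehat E\subset T\widehat M$ be the subbundle that corresponds to $P_\delta V$ under module isomorphisms. It is $\delta$-invariant. Choose $N$ such that $D\delta^N$ has norm at most $1/4$ on the stable bundle of $\delta$ in $TM$. Cover $M$ by finitely many compact subsets of chart domains, and assign one of these charts $w$ to each point $y$. For a fixed small $r$, identify $T_y\widehat M$ with $T_yM$ by $\ell_{y,r}(w)^{-1}$. These identifications and their inverses are uniformly bounded. Under them, $\widehat E$ is within $o(1)$ of the stable bundle, and $\widehat D\delta^N=D\delta^N+o(1)$ by \eqref{eq:newD}. So $\widehat D\delta^N$ has norm at most $1/2$ on $\widehat E$ if $r$ is small. Applying this to $\delta$ and $\delta^{-1}$ completes the proof of (2) and (3).\qed

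\section{Smoothness of $\widehat J$ and of the action}\label{sec7}

On $\widehat M$ the stable bundles are $C^{0.8}$ and tangent to foliations with $C^1$ leaves. This is enough regularity to use their integrability directly.

\begin{theorem}\label{smooth}
There is a $C^\infty$ structure on $\widehat M$, compatible with its $C^{1.8}$ structure, in which $\widehat J$ and the action of $\Gamma$ are $C^\infty$.
\end{theorem}

\subsection{Divergence-free coordinates}
A matrix $T$ near $1$ factors as $(1+T^\perp(T^\circ)^{-1})T^\circ$. So every module structure on $V$ near $\rho$ has the form
\[
\rho_\beta=(1+\beta)\rho(1+\beta)^{-1}
\]
for a unique small $\beta\in\clie^\perp$, which depends smoothly on the structure. The following normalization is modeled on \cite{Ma}.

\begin{lemma}\label{gauge}
Every point of $\widehat M$ lies in a $C^{1.8}$ chart in which $\widehat J=\rho_\beta$, where $\beta\in C^{0.8}$ is as small as we like and $\dv\beta=0$.
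\end{lemma}

\begin{proof}
Make a linear change of coordinates so that $\widehat J=\rho$ at the point. Then dilate and cut off. We obtain a function $\beta_0$ on $\Tbb^d$, arbitrarily small in $C^{0.8}$, such that $\widehat J=\rho_{\beta_0}$ near $0$. Let $\psi=\id+v$, where $v\in C^{1.8}(\Tbb^d,V)$ is small and has mean zero. Then $\psi_*\rho_{\beta_0}=\rho_\beta$, where
\[
\beta\circ\psi=T^\perp(T^\circ)^{-1},\qquad T=(1+Dv)(1+\beta_0).
\]
By a change of variables, $\dv\beta=0$ is equivalent to
\[
\dv\big[\det(1+Dv)\,T^\perp(T^\circ)^{-1}(1+Dv^{\mathsf t})^{-1}\big]=0 .
\]
The left side is a smooth function of $(v,\beta_0)\in C^{1.8}\times C^{0.8}$ with values in the Banach space $\dv C^{0.8}(\Tbb^d,\End V)$. It vanishes at $(0,0)$. Its partial derivative in $v$ there is the self-adjoint elliptic operator $\dv\db_0$, which is an isomorphism by the Schauder estimates. Apply the implicit function theorem.
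\end{proof}

\subsection{Proof of Theorem~\ref{smooth}}
Work in a chart given by Lemma~\ref{gauge}. For a point $x$ put $A=1+\beta(x)$. Let $\Ecal_x$ be the constant coefficient operator formed by $\dv$ and by
\[
j\longmapsto(1-P_\delta)A^{-1}\big((\partial_{AP_\delta v}j)P_\delta v'-(\partial_{AP_\delta v'}j)P_\delta v\big)
\qquad(\delta\in\Scal_0,\ v,v'\in V).
\]
It depends smoothly on $\beta(x)$ and equals $\Ecal$ when $\beta(x)=0$. As $\beta$ is small, the $\Ecal_x$ lie in a compact family of elliptic operators.

Fix $\delta\in\Scal_0$, put $P=P_\delta$, and use the coordinates $z\mapsto x+Az$ on the region $|z|\le CR$. There the stable bundle of $\delta$ is the graph of a map $a(z)\colon PV\to(1-P)V$ with
\[
a(z)=(1-P)A^{-1}\big(\beta(x+Az)-\beta(x)\big)P+O(R^{1.6}).
\]
The stable leaf through a point $z_0$ is a $C^1$ graph of slope $O(R^{0.8})$. So it stays within $O(R^{1.8})$ of the plane $z_0+PV$. Along the leaf, $a$ is the differential of the graphing function. Since $a\in C^{0.8}$ and $0.8\cdot1.8=1.44$, the restriction of $a$ to the plane differs from this exact form by $O(R^{1.44})$. The same is therefore true of $(1-P)A^{-1}\beta P$, on every such plane.

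Integrate by parts on each plane, and use $\dv\beta=0$. We obtain \eqref{eq:LP} for $\beta$, with $k=1$ and $\sigma=1.44$. By Lemma~\ref{LP}, $\beta\in C^{1.44}$. Dividing \eqref{eq:LP} by $R$ and letting $R\to0$ gives $(\Ecal_x\beta)(x)=0$ for all $x$. By (E3), $\beta$ is $C^\infty$.

So $\widehat M$ is covered by charts in which $\widehat J$ is smooth. Let $F$ represent $\gamma\in\Gamma$ in two such charts. Then $F\in C^{1.8}$, and
\[
D_xF\,\widehat J_x(g)-\widehat J_{F(x)}(\gamma g\gamma^{-1})\,D_xF=0
\]
for all $g$. Finitely many $g$, whose images span $\Acal$, give a system as in (E3). It is elliptic because there is no intertwining map of rank one. Hence $F$ is $C^\infty$. The case $\gamma=1$ shows that these charts form a $C^\infty$ atlas, and the general case shows that the action is smooth.\qed

\section{Invariant connection, infranilmanifold, and conjugacy}\label{sec8}

We now have a $C^\infty$ Anosov action on $\widehat M$ with a $C^\infty$ equivariant module structure. In particular its stable and unstable bundles are $C^\infty$.

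\subsection{The connection}

\begin{lemma}\label{connection}
There is a $\Gamma$-invariant $C^\infty$ connection $\nabla$ on $\widehat M$ with $\nabla\widehat J=0$.
\end{lemma}

\begin{proof}
The module isomorphisms $V\to T_x\widehat M$ form a principal bundle with group $Z=\operatorname{Aut}_G(V)$. Its connections are the affine connections that make $\widehat J$ parallel. Two of them differ by a tensor of type $V^*\otimes\clie$, and their torsions differ by its antisymmetrization. By Lemma~\ref{korn}, antisymmetrization is injective on $V^*\otimes\clie$. The group $Z\rho(G)$ preserves its image in $\Lambda^2V^*\otimes V$. This group is closed under transposition, so it also preserves the orthogonal complement $\mathcal T$. Hence exactly one of these connections has torsion of type $\mathcal T$. In module frames the derivative of $\gamma$ lies in $Z\rho(\gamma)$. So $\gamma$ preserves both conditions, and it preserves the connection.
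\end{proof}

\subsection{The affine conjugacy}

\begin{proof}[Proof of Theorem~\ref{main}, except (2)]
The map $f=\alpha(\gamma_0)$ is transitive, because $\mu$ has full support. By Theorem~\ref{BL}, a $C^\infty$ diffeomorphism $h\colon\widehat M\to X=\Pi\backslash N$ conjugates it to an affine map. Identify $\widehat M$ with $X$. Let $\nabla^0$ be the connection for which left-invariant fields are parallel. We show that $\nabla=\nabla^0$.

Lift $f$ to the nilmanifold $(\Pi\cap N)\backslash N$. In a left-invariant frame its derivative is constant. So the matrix entries of the tensors $\widehat J(g)$ span a finite-dimensional $f$-invariant space of continuous functions. An affine Anosov map is mixing for Haar measure, so these functions are constant. Thus $\nabla^0\widehat J=0$. It follows that $S=\nabla-\nabla^0$ is an $f$-invariant $1$-form with values in the commutant of $\widehat J$. This is also the commutant of the stable projections of the elements of $\Scal$.

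Apply Theorem~\ref{zimmer} on $\widehat M$ to an ergodic component of $\mu$, and call the representation $\rho'$. As in \S\ref{sec3}, $\rho'(\gamma_0)$ is hyperbolic. By Lemma~\ref{algebra}, the frames $B_x$ identify the above commutant with the commutant $\clie'$ of $\rho'(G)$. In these frames $f$ acts on $V^*\otimes\clie'$ by a fixed hyperbolic matrix times a commuting compact cocycle. By Poincar\'e recurrence, an invariant section vanishes almost everywhere. Thus $S=0$ $\mu$-almost everywhere, and hence everywhere.

So $\Gamma$ preserves $\nabla^0$. A lift of $\gamma$ to $N$ then carries left-invariant fields to left-invariant fields and preserves their brackets. It is therefore affine.

By Theorem~\ref{atlas}(1), $h\colon M\to X$ is in $W^{1,p}$, and $h^{\pm1}$ are H\"older with every exponent less than $1$. Any large $p$ satisfies \eqref{eq:p}. The conjugacies obtained from two values of $p$ differ by a conjugacy between affine Anosov maps, which is affine. This proves (1).
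\end{proof}

\subsection{Regularity of the conjugacy}
We combine information along stable and unstable leaves by an elliptic estimate, in the spirit of \cite{LMM}. Here we use only the smoothness of the leaves.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
We may assume that $r$ is finite. The $G$-translates of $P_{\gamma_0}V$ span $V$, since $H_0$ would be positive and traceless on the quotient. The same holds for the unstable space. By Zariski density and compactness, there is a finite symmetric set $\Scal_1\subset\Scal$ with the following property: every nonzero $\xi\in V^*$ is nonzero on both $P_\delta V$ and $P_{\delta^{-1}}V$ for some $\delta\in\Scal_1$.

Put $g=h^{-1}$, and work in smooth local coordinates on $X$ and $M$. Fix $0<\theta<\frac12\min(r-1,1)$ such that $Q_\delta\circ g\in C^\theta$ for $\delta\in\Scal_1$. Fix an integer $k>r+1$. We claim that for nonintegral $s$ and $\sigma$,
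\begin{equation}\label{eq:boot}
g\in C^s,\quad \tfrac12\le s<\sigma\le\min(r,s+\theta)\quad\Longrightarrow\quad g\in C^\sigma .
\end{equation}

Let $\delta\in\Scal_1$, and put $Q'=1-Q_\delta\circ g$. Let $Y$ belong to a smooth local frame of the stable bundle of $\alpha_0(\delta)$, and let $y_t$ be its flow line through $y$. The $C^s$ curve $g(y_t)$ lies in the local stable manifold of $g(y)$. So $c(t)=g(y_t)-g(y)$ satisfies
\[
Q'(y)c(t)=\Phi_y\big((1-Q'(y))c(t)\big),
\]
where $\Phi_y$ is uniformly $C^r$, $\Phi_y(0)=0$ and $D\Phi_y(0)=0$. If $s<1$, the right side is $O(|t|^{s\min(r,2)})$. If $s>1$, replace $c$ on the right by its Taylor polynomial. This makes the right side a $C^r$ function of $t$ and changes it by $O(|t|^{s+\min(r-1,1)})$. In both cases $Q'(y)c(t)$ is within $O(|t|^\sigma)$ of a polynomial of degree less than $k$.

Now fix $x$, and let $|y-x|,|t|\le CR$. The curve $c(t)$ is within $O(R^s)$ of such a polynomial, and $Q'(x)-Q'(y)=O(R^\theta)$. So $Q'(x)g(y_t)$ is within $O(R^\sigma)$ of a polynomial in $t$ of degree less than $k$. For $\phi$ supported in the unit ball, put $\phi_R(y)=R^{-d}\phi((y-x)/R)$. Integration by parts along the flow lines gives
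\[
R^k\big|\langle Q'(x)Y^kg,\phi_R\rangle\big|\le CR^\sigma\|\phi\|_{C^k}.
\]
We may replace $Y^k$ by the constant coefficient operator $\partial_{Y(x)}^k$. Indeed, the top order coefficients of the difference vanish at $x$. Writing $g$ as its Taylor polynomial at $x$ plus $O(R^s)$, we see that the error is $O(R^k+R^{s+1})\|\phi\|_{C^k}$.

Thus \eqref{eq:LP} holds for $g$ and the operator $\Ecal_x=\big((1-Q_\delta(g(x)))\,\partial^k_{Y(x)}\big)_{\delta,Y}$. This operator is elliptic: given $\xi\ne0$, the choice of $\Scal_1$ yields a $\delta$ such that the kernel of the symbol is killed by both $1-Q_\delta$ and $1-Q_{\delta^{-1}}=Q_\delta$. Lemma~\ref{LP} proves \eqref{eq:boot}.

Starting from $g\in C^{1/2}$, we reach $g\in C^r$ in finitely many steps. By part (1), $|g(y)-g(z)|\ge c_\eps|y-z|^{1+\eps}$ for every $\eps>0$. Since $r>1$, this forces $Dg$ to be injective everywhere. So $h$ is a $C^r$ diffeomorphism.
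\end{proof}

\subsection{Sharpness}
We use the $\log\log$ spiral and stretch, familiar from the Beltrami equation with continuous coefficients.

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $\SL(n,\Zbb)$ act linearly on $\Tbb^{2n}=\Cbb^n/\Zbb[i]^n$. For a small $\eps>0$, choose a smooth function $\varphi$ on $(0,\infty)$ that equals $\eps\log\log(1/t)$ near $0$, vanishes for $t\ge1/4$, and satisfies $|t\varphi'(t)|\le1/2$. For $\omega\in\{i,1\}$ put
\[
g(z)=e^{\omega\varphi(|z|)}z\qquad(|z|\le1/4),
\]
and extend $g$ by the identity. It is a homeomorphism, and a diffeomorphism away from $0$. For $\omega=i$ it preserves volume. In both cases the action $\alpha(\gamma)=g\gamma g^{-1}$ preserves a measure of full support.

As $z\to0$ we have $D_zg=e^{\omega\varphi(|z|)}(\id+o(1))$ and $\varphi(|\gamma z|)-\varphi(|z|)\to0$. So the derivative of $\alpha(\gamma)$ tends to $\gamma$, and $\alpha$ is $C^1$. Let $\gamma$ be hyperbolic. Its stable and unstable spaces are complex subspaces, so their images under $Dg$ extend continuously to $0$. The function $\log d(z,0)$ changes by $O(|m|)$ under $\gamma^m$. Hence $\|D_{\gamma^mz}g\|\,\|(D_zg)^{-1}\|$ grows at most polynomially in $|m|$, uniformly in $z$. Therefore $\alpha(\gamma)$ is Anosov.

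Every conjugacy from $\alpha$ to an affine action is $g^{-1}$ followed by an affine map. For $\omega=i$ the map $g$ is not differentiable at $0$, and for $\omega=1$ it is not Lipschitz.
\end{proof}

\end{document}
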